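\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\N{\mathcal{N}}
\def\Re{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title{The Critical Exponent of the Neumann Problem\\ for the Stokes Equations in Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize, up to the endpoint, the exponents $p$ for which the $L^p$ Neumann problem for the Stokes equations is solvable in all bounded convex domains of $\R^d$. They form an interval $(1,p_d)$, where $p_d$ is determined by homogeneous solutions in convex cones. We prove that $p_d>16$ in every dimension and that, in contrast with Laplace's equation, $p_d<\infty$ in high dimensions. Analogous results hold for $W^{1,p}$ estimates.
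\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge3$, be a bounded convex domain with outward normal $n$. For a velocity $u$ and a pressure $\phi$ write $T=\nabla u-\phi I$, where $(\nabla u)_{ij}=\partial_ju_i$. We consider the problem
\begin{equation}\label{NP}
\left\{\begin{aligned}
-\Delta u+\nabla\phi=0,\quad \dv u&=0&&\text{in }\Omega,\\
Tn&=g&&\text{on }\partial\Omega,\\
T^*&\in L^p(\partial\Omega).
\end{aligned}\right.
\end{equation}
Here $T^*(x)$ is the supremum of $|T|$ over $\Gamma(x)=\{y\in\Omega:|y-x|<C_0\operatorname{dist}(y,\partial\Omega)\}$, with $C_0$ large, and the boundary values are limits within $\Gamma(x)$ for a.e.\ $x$. Since $|T|^2=|\nabla u|^2+d|\phi|^2$, the function $T^*$ is comparable to $(\nabla u)^*+(\phi)^*$. The problem is called \emph{uniquely solvable} if every $g$ in $L^p_0(\partial\Omega)$, the space of $L^p$ vector fields of mean zero, has a solution, unique up to constants for $u$, and
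\begin{equation}\label{est}
\|T^*\|_{L^p(\partial\Omega)}\le C\|g\|_{L^p(\partial\Omega)}.
\end{equation}

To state the main result, consider all open convex cones $K\subset\R^k$ with vertex $0$, and all complex weak solutions in $K$ with zero Neumann data such that $T\not\equiv0$, $T\in L^2(K\cap B(0,1))$, and $T$ is homogeneous of some degree $\lambda-1\in\mathbb C$. Let $\mu_k$ be the least nonnegative upper bound of the numbers $1-\Re\lambda$. With $1/0=\infty$, set
\[
p_d=\min_{3\le k\le d}\frac{k-1}{\mu_k},\qquad q_d=\min_{3\le k\le d}\frac{k}{\mu_k}.
\]

\begin{thm}\label{main}
Let $d\ge3$.
\begin{enumerate}
\item[(a)] If $1<p<p_d$, then \eqref{NP} is uniquely solvable in every bounded convex domain in $\R^d$. If $p_d<p<\infty$, there is a bounded convex domain in $\R^d$ in which it is not.
\item[(b)] We have $p_d>16$. Thus \eqref{NP} is uniquely solvable for $1<p\le16$ in every dimension.
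\item[(c)] There exists $d_0$ such that $p_d=p_{d_0}<\infty$ for all $d\ge d_0$.
\end{enumerate}
\end{thm}

\begin{remark}
Geng and Shen \cite{GS} proved solvability in convex domains for $1<p<\infty$ if $d=2$, for $1<p<4+\e$ if $d=3$, and for $\frac{2(d-1)}{d+1}-\e<p<\frac{2(d-1)}{d-2}+\e$ if $d\ge4$. They left open whether these bounds are sharp. Miao and Peng \cite{MP} raised the upper bound to
\[
\frac{1}{d-2}\Big(2(d-1)+\frac{2(d+1)}{d(d-1)}\Big),
\]
which equals $16/3$ for $d=3$, and kept the lower bound. Apart from $\e=\e(\Omega)$, both ranges shrink to $p=2$ as $d\to\infty$.
\end{remark}

The same method applies to weak solutions with inhomogeneous data.

\begin{thm}\label{main2}
Let $\Omega\subset\R^d$, $d\ge3$, be a bounded convex domain and $q_d'<p<q_d$. Let $f,F\in L^p(\Omega)$ and $g\in B^{-1/p,p}(\partial\Omega)$, and suppose that the right-hand side of
\[
\int_\Omega T\cdot\nabla\varphi=-\int_\Omega f\cdot\nabla\varphi+\int_\Omega F\cdot\varphi+\langle g,\varphi\rangle,\qquad\varphi\in C^\infty(\R^d;\R^d),
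\]
vanishes for constant $\varphi$. Then this problem has a solution $(u,\phi)\in W^{1,p}\times L^p$ with $\dv u=0$, unique up to constants for $u$, and
\[
\|T\|_{L^p(\Omega)}\le C\big\{\|f\|_{L^p(\Omega)}+\|F\|_{L^p(\Omega)}+\|g\|_{B^{-1/p,p}(\partial\Omega)}\big\}.
\]
For each finite $p>q_d$ this fails in some bounded convex domain. Moreover, $q_d>22$ for all $d$, and $q_d<\infty$ for $d\ge d_0$.
\end{thm}

\begin{remark}
The range obtained in \cite{GS} for this estimate is $|\frac1p-\frac12|<\frac1d+\e$. Our results leave some questions open. We do not compute $p_d$ or $d_0$, we do not treat the endpoint $p=p_d$, and we do not decide whether $p_3=\infty$.
\end{remark}

In Lipschitz domains, \eqref{NP} was solved for $p=2$ by Fabes, Kenig and Verchota \cite{FKV}, and the lower bounds quoted above are due to Mitrea and Wright \cite{MW}. For Laplace's equation in a convex domain the Neumann problem is solvable for all $1<p<\infty$ \cite{GS10}; see also \cite{KS,Ma}. Theorem \ref{main}(c) shows that this result does not extend to the Stokes equations.

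We now outline the proofs. As in \cite{GS,MP,To}, convexity enters through Grisvard's identity \cite{Gr}. In Section 3 we combine a weighted form of it with a Rellich identity and a Poincar\'e inequality on the sphere to bound $\mu_k$. That Poincar\'e inequality was used for the Laplacian by Maz'ya \cite{Ma}. In Section 4 we pass from cones to general domains, using the quantitative stratification idea of Cheeger and Naber \cite{CN}. Section 5 derives the global estimates by the real variable method of Shen \cite{Sh} for $p>2$, and by the method of Dahlberg and Kenig \cite{DK} for $p<2$.

Section 6 contains the counterexample. A cone $K_0\times\R$ has linear solutions. When the cone is bent, their degree $\lambda=1$ moves according to the eigenvalues of a boundary average of the Neumann matrix of $K_0$. For the Laplacian such an average is positive. For the Stokes equations in certain thin elliptic cones, we find one with a negative eigenvalue.

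\section{Weighted $W^{2,2}$ estimates}

Let $\Omega$ be open and convex, and let $U\subset\R^d$ be open. We call $(u,\phi)$, or $T$, a \emph{null solution} in $\Omega\cap U$ if $(u,\phi)\in W^{1,2}\times L^2$ on $\Omega\cap B$ for every ball $B\Subset U$, $\dv u=0$, and
\[
\int_\Omega T\cdot\nabla\varphi=0\qquad\text{for all }\varphi\in C_0^\infty(U;\R^d).
\]
If $U$ is not mentioned, then $U=\R^d$. For $x\in\overline\Omega$ put $D(x,r)=\Omega\cap B(x,r)$, $I(x,r)=\partial\Omega\cap B(x,r)$, and
\[
E(x,r)=\Big(r^{-d}\int_{D(x,r)}|T|^2\Big)^{1/2},\qquad\Theta(x,r)=r^{-d}|D(x,r)|.
\]
By convexity $\Theta(x,r)$ is nonincreasing in $r$. The scaled Sobolev and Poincar\'e constants of $D(x,r)$ depend only on $d$ and a lower bound for $\Theta(x,r)$.

The next lemma is a weighted version of \cite[Theorem 2.1]{GS}, without smoothness assumptions.

\begin{lemma}\label{W22}
If $T$ is a null solution in $\Omega\cap U$ and $0\le\psi\in C_0^\infty(U)$, then
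\begin{equation}\label{weighted}
\int_\Omega\psi\big(|\nabla^2u|^2+|\nabla\phi|^2\big)\le\int_\Omega T_{li}\overline{T_{lj}}\,\partial_i\partial_j\psi ,
\end{equation}
with summation over repeated indices. In particular, if $B(x,s)\subset U$ and $r<s$,
\begin{equation}\label{cacc}
\int_{D(x,r)}|\nabla T|^2\le\frac{C_d}{(s-r)^2}\int_{D(x,s)}|T|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $T$ is real. If $\partial\Omega$ is smooth, so is $T$, up to the boundary. Each row $v$ of $T$ is divergence free and tangent to $\partial\Omega$. Hence $n\cdot(v\cdot\nabla)v=-v\cdot(v\cdot\nabla)n\le0$ on $\partial\Omega\cap U$, and
\[
\int_\Omega\psi\,\partial_iv_j\partial_jv_i=\int_\Omega\psi\dv\big((v\cdot\nabla)v\big)\le-\int_\Omega v_i\,\partial_iv_j\,\partial_j\psi=\int_\Omega v_iv_j\,\partial_i\partial_j\psi .
\]
Summing over the rows gives \eqref{weighted}, since $\partial_iT_{lj}\partial_jT_{li}=|\nabla^2u|^2+|\nabla\phi|^2$.

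In general, a partition of unity reduces us to $\psi\in C_0^\infty(B)$ for a ball $B\Subset U$. Let $D_m$ be smooth convex domains decreasing to $D=\Omega\cap B$. Solve the variational problem
\[
\dv u_m=0,\qquad\int_{D_m}T_m\cdot\nabla\varphi=\int_DT\cdot\nabla\varphi\quad\text{for }\varphi\in W^{1,2}(D_m).
\]
Then $T_m$ is a null solution in $D_m\cap B$. Extend all gradients and pressures by zero. The choices $\varphi=u_m$ and $\varphi=\nabla\Delta^{-1}(\phi_m-\phi)$ give
\[
\|\nabla u_m\|_2^2=\int\nabla u\cdot\nabla u_m,\qquad\|\phi_m-\phi\|_2\le\|\nabla u_m-\nabla u\|_2 .
\]
So $T_m$ is bounded in $L^2$. By uniqueness for the variational problem in $D$ it converges weakly to $T$, and the two relations show that it converges strongly. Now \eqref{weighted} follows by lower semicontinuity.
\end{proof}

\begin{lemma}\label{compact}
Let $\Omega_m$ be convex, with $0\in\overline{\Omega_m}$ and $|\Omega_m\cap B(0,1)|\ge c_0>0$. Let $T_m$ be null solutions in $\Omega_m\cap B(0,R)$, bounded in $L^2$ and extended by zero. Along a subsequence, $\Omega_m$ converges locally to a convex domain, and $T_m$ converges in $L^2(B(0,r))$, for each $r<R$, to a null solution for that domain.
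\end{lemma}

\begin{proof}
Blaschke's selection theorem and interior estimates give a.e.\ convergence. By \eqref{cacc} and the Sobolev inequality, $T_m$ is bounded in $L^q(B(0,r))$ for some $q>2$. Hence it converges in $L^2$, and the weak formulation passes to the limit.
\end{proof}

\section{Estimates in convex cones}

For a convex cone $K\subset\R^k$ we write $G=K\cap S^{k-1}$, $r=|x|$ and $\theta=x/r$. We use the following theorem of Escobar \cite{Es}. If $k\ge3$ and $\partial G$ is smooth and nonempty, the first nonzero Neumann eigenvalue of $G$ is at least $k-1$, with equality only for a hemisphere. By exhaustion, for every convex cone,
\begin{equation}\label{poinc}
(k-1)\int_G\Big|f-\fint_Gf\Big|^2\le\int_G|\nabla_{S^{k-1}}f|^2 .
\end{equation}

\begin{thm}\label{cone}
We have $\mu_1=\mu_2=0$ and $\mu_k\le\frac12(1-k^{-1/2})$ for $k\ge3$. Moreover, $\mu_3<1/8$, and $\mu_k<k/22$ for all $k$.
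\end{thm}

\begin{proof}
Let $T\not\equiv0$ be a null solution in $K$, homogeneous of degree $\lambda-1$, with $\mu=1-\Re\lambda>0$. Put $\kappa=k-2\mu$. By \eqref{cacc}, $\nabla T$ is square integrable near $0$. This forces $\kappa>2$, and so $k\ge3$.

Let $\langle\cdot\rangle$ be the average over $G$ and $\|f\|^2=\langle|f|^2\rangle$. If $\nabla u=0$, then $\phi$ is constant and hence zero. So we may assume $\|\nabla u\|=1$. The field $w=(x\cdot\nabla)u$ is homogeneous of degree $\lambda$, $\nabla w=\lambda\nabla u$, and $T\theta=w-\phi\theta$ on $G$. Set
\[
f=w\cdot\theta,\qquad J=-\kappa\Re\langle\phi\bar f\rangle,\qquad m=|\langle\phi\rangle|^2,\qquad s=\|\phi-\langle\phi\rangle\|.
\]

Fix $0\le\zeta\in C_0^\infty(\R)$ with $\int\zeta=1$. Let $\eta$ be homogeneous of degree $2-k-\lambda$ and of class $W^{1,2}$ on $G$. Testing with $\zeta(\log r)\eta$ gives $\langle T\cdot\nabla\eta\rangle=0$, because $\int\zeta'=0$. For $\eta=r^{-\kappa}\bar w$ this reads $\bar\lambda=\kappa\langle T\theta\cdot\bar w\rangle$. Its real part is
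\begin{equation}\label{c1}
1-\mu=\kappa\|w\|^2+J .
\end{equation}
For $\eta=r^{1-k-\lambda}x$ it reads $\langle f\rangle=\big(1-\frac{k}{k-1+\lambda}\big)\langle\phi\rangle$. Since $\Re\frac{k}{k-1+\lambda}-1\le\frac{\mu}{k-\mu}\le\frac\mu\kappa$, we obtain
\begin{equation}\label{c2}
J_0:=J-\mu m\le\kappa s\|w\| .
\end{equation}

Next take $\psi=\zeta(\log r)r^{2-\kappa}$ in \eqref{weighted}. The terms with $\zeta'$ and $\zeta''$ integrate to zero, and \eqref{c1} gives
\[
\frac{\|\nabla^2u\|^2+\|\nabla\phi\|^2}{\kappa-2}\le\kappa\|T\theta\|^2-\|T\|^2=J-\mu-2\mu\|\phi\|^2 .
\]
Since $|\nabla^2u|^2\ge|\Delta u|^2/k=|\nabla\phi|^2/k$, it follows from \eqref{poinc} that
\begin{equation}\label{c3}
\gamma s^2\le J_0-\mu,\qquad\text{where }\gamma=\frac{k^2-1}{k(\kappa-2)}+2\mu .
\end{equation}
By \eqref{c1} and \eqref{c3}, $\mu\le J_0\le1-\mu$, so $\mu\le1/2$. Inserting both into \eqref{c2}, we get
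\[
(\gamma/\kappa)J_0^2\le(J_0-\mu)(1-\mu-J_0)=-J_0^2+J_0-\mu(1-\mu).
\]
The discriminant must be nonnegative. Thus $4\mu(1-\mu)(1+\gamma/\kappa)\le1$, that is,
\[
H_k(\mu):=\frac{4\mu(1-\mu)}{k-2\mu}\Big(k+\frac{k^2-1}{k(k-2-2\mu)}\Big)\le1 .
\]
As $1+\gamma/\kappa\ge1+\frac{k^2-1}{k^2(k-2)}\ge\frac k{k-1}$, we find $(1-2\mu)^2\ge1/k$. This is the first bound, and it implies $\mu_k<k/22$ for $k\ge7$. Finally, $H_k$ is continuous and increasing on $(0,1/2)$, and
\[
H_3(\tfrac18)>1.04,\quad H_4(\tfrac4{22})>1.02,\quad H_5(\tfrac5{22})>1.06,\quad H_6(\tfrac6{22})>1.11.\qedhere
\]
\end{proof}

Since $22(k-1)/k>16$ for $k\ge4$, Theorem \ref{cone} shows that $p_d>16$ and $q_d>22$. From now on we also put $\mu_0=0$.

\begin{lemma}\label{liouville}
Let $K=K'\times\R^{d-k}$, where $K'\subset\R^k$ is a convex cone, and let $\mu>\mu_k$. A null solution in $K$ with $E(0,r)=O(r^{-\mu})$ as $r\to\infty$ satisfies $T=0$.
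\end{lemma}

\begin{proof}
Let $\mathcal V$ be the complex vector space of all such $T$. We first show, by the argument of \cite{CM,Li}, that $\dim\mathcal V<\infty$. On a subspace of dimension $l$ consider the forms $Q_r(T)=\int_{D(0,r)}|T|^2$. They increase with $r$ and are positive definite, by interior analyticity. As $\det Q_r=O(r^{ld})$, there is $r$ with $\det Q_{2r}\le2^{l(d+1)}\det Q_r$. Hence $Q_{2r}\le4^{d+1}Q_r$ on a subspace of dimension at least $l/2$. Rescale to $r=1$. By \eqref{cacc}, $\|T\|_{W^{1,2}(D(0,1))}\le C_d\|T\|_{L^2(D(0,1))}$ on this subspace, and Rellich's theorem bounds $l$.

Suppose $\mathcal V\ne\{0\}$. The dilations act on $\mathcal V$, so it contains nonzero homogeneous elements. Choose one whose degree $\lambda-1$ has the least real part. Then $1-\Re\lambda\ge\mu$. If $t$ is a coordinate of $\R^{d-k}$, then $\partial_tT\in\mathcal V$ by \eqref{cacc}, and so $\partial_tT=0$ by minimality. Thus $\partial_tu$ is constant and homogeneous of nonzero degree, hence zero. As before, \eqref{cacc} now gives $\Re\lambda>2-k/2$ and $k\ge3$.

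The functions $(u_1,\dots,u_k,\phi)$ form a null solution in $K'$, which is trivial because $\mu>\mu_k$. Every other component $h$ of $u$ is harmonic in $K'$ with zero Neumann data. If $\lambda\ne0$ and $h$ is not constant, then $\lambda(\lambda+k-2)$ is a Neumann eigenvalue of $K'\cap S^{k-1}$. By \eqref{poinc} this is impossible for $2-k/2<\Re\lambda<1$. If $\lambda=0$, then $h=c\log r+h_0(\theta)$ with $\Delta_{S^{k-1}}h_0=(2-k)c$, and the Neumann condition forces $h$ to be constant. So $T=0$, a contradiction.
\end{proof}

\begin{lemma}\label{decay}
Let $K$ and $\mu$ be as in Lemma \ref{liouville}, with $\Theta(0,1)\ge c_0$. Null solutions in $D(0,1)$ satisfy $E(0,\rho)\le C\rho^{-\mu}E(0,1)$ for $0<\rho<1$, where $C=C(d,\mu,c_0)$.
\end{lemma}

\begin{proof}
Otherwise there are $K_m,T_m,\rho_m$ with $\rho_m^\mu E_m(0,\rho_m)>mE_m(0,1)$. Let $r_m$ maximize $r^\mu E_m(0,r)$ on $[\rho_m,1]$. Since $E_m(0,r)\le r^{-d/2}E_m(0,1)$, we have $r_m\to0$. The solutions $T_m(r_mx)/E_m(0,r_m)$ satisfy $E(0,1)=1$ and $E(0,r)\le r^{-\mu}$ for $1\le r\le1/r_m$. A limit given by Lemma \ref{compact} contradicts Lemma \ref{liouville}.
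\end{proof}

\section{Local estimates in convex domains}

In this section $\Omega$ is any convex domain with $\Theta(x,1)\ge c_0$ for all $x\in\overline\Omega$. This class is preserved by translations and by dilations with factor at least $1$. Constants depend on $\Omega$ only through $d$ and $c_0$. We treat two cases together:
\[
(S,\ell,\bar p)=(\partial\Omega,\,d-1,\,p_d)\qquad\text{or}\qquad(S,\ell,\bar p)=(\overline\Omega,\,d,\,q_d).
\]
The set $S$ carries $\ell$-dimensional Hausdorff measure. If $p<\bar p$, then
\begin{equation}\label{cond}
p\mu_k+d-k-\ell\le0\qquad\text{for }d-\ell\le k\le d .
\end{equation}

\begin{lemma}\label{step}
For each $\e>0$ there is $A\ge1$, and for each integer $M\ge2$ there is then $\delta\in(0,1)$, with the following property. Let $Q$ be a unit cube and
\[
Z=\{x\in Q\cap S:\ \Theta(x,1)-\Theta(x,1/\delta)\le\delta\}.
\]
There is an integer $k\in[d-\ell,d]$ such that
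\begin{enumerate}
\item[(i)] $Z$ meets at most $AM^{d-k}$ of the $M^d$ subcubes of $Q$ of side $1/M$;
\item[(ii)] $E(x,1/M)\le AM^{\mu_k+\e}E(x,1)$ for all $x\in Z$ and all null solutions in $D(x,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that this fails for a fixed $M$, domains $\Omega_m$, and $\delta_m\to0$. The sets $Z_m$ are nonempty. We may assume that $Q$ is fixed and that $\Omega_m$ converges locally to a convex domain $K$.

Let $x$ be a limit point of a sequence $x_m\in Z_m$. In $K$, the function $\Theta(x,r)$ is constant for $r\ge1$. The nested open convex sets $r^{-1}(K-x)\cap B(0,1)$, $r\ge1$, therefore coincide, and $K$ is a cone with vertex $x$. The vertices of $K$ form an affine subspace, along which $K$ is invariant. Call its dimension $d-k$. If $S=\partial\Omega$, then $x\in\partial K$ and so $k\ge1$.

For large $m$ the set $Z_m$ lies within distance $1/M$ of this subspace. This gives (i) if $A\ge C_d$. So (ii) fails for all large $m$, at points $x_m\in Z_m$ and for solutions with $E(x_m,1)=1$. By Lemma \ref{compact}, we obtain a vertex $x$ of $K$ and a null solution with $E(x,1)\le1$ and $E(x,1/M)\ge AM^{\mu_k+\e}$. This contradicts Lemma \ref{decay} if $A=A(d,\e,c_0)$ is large.
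\end{proof}

\begin{lemma}\label{strat}
Let $T$ be a null solution in $D(x_0,2)$ with $E(x_0,2)\le1$, and let $S_0=S\cap B(x_0,1)$. For $0<r\le1$, $2\le p<\bar p$ and $\e>0$,
\begin{equation}\label{two}
\sup_{x\in S_0}E(x,r)\le Cr^{-1/2},\qquad\|E(\cdot,r)\|_{L^p(S_0)}\le C_{p,\e}\,r^{-3\e}.
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{cone} we may assume that $\mu_k+2\e\le1/2$ for all $k\le d$. In Lemma \ref{step} choose $M$ with $A^{p+1}\le M^{p\e}$. It suffices to consider $r=M^{-J}$.

Call an integer $j\ge0$ \emph{bad} for $x$ if $\Theta(x,M^{-j})-\Theta(x,M^{-j}/\delta)>\delta$. Since $\Theta(x,\cdot)$ is monotone and bounded, each $x$ has at most $L=L(d,M,\delta)$ bad integers. The ratio $E(x,M^{-j-1})/E(x,M^{-j})$ never exceeds $M^{d/2}$. If $j$ is not bad, it is at most $M^{1/2}$, by (ii) after rescaling. This proves the first estimate.

For $\mathcal B\subset\{0,\dots,J-1\}$, let $S_{\mathcal B}$ be the set of $x\in S_0$ whose set of bad integers below $J$ is $\mathcal B$. Put
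\[
m_j=\sum_QM^{-j\ell}\sup_{x\in Q\cap S_{\mathcal B}}E(x,M^{-j})^p ,
\]
where $Q$ runs over the cubes of the standard grid of side $M^{-j}$ that meet $S_{\mathcal B}$. Then $m_0\le C$, and $m_{j+1}\le M^{d+dp/2}m_j$ for all $j$. If $j<J$ and $j\notin\mathcal B$, we apply Lemma \ref{step} to each $Q$ and use \eqref{cond}:
\[
m_{j+1}\le A^{p+1}\max_{d-\ell\le k\le d}M^{d-k-\ell+p\mu_k+p\e}\,m_j\le M^{2p\e}m_j .
\]
Hence $\int_{S_{\mathcal B}}E(x,M^{-J})^p\le Cm_J\le CM^{2p\e J}$. At most $(J+1)^L$ of the sets $S_{\mathcal B}$ are nonempty, and the second estimate follows.
\end{proof}

\begin{thm}\label{local}
If $T$ is a null solution in $D(x_0,3)$ and $2\le p<\bar p$, then
\[
\Big\|\sup_{0<r\le1}E(\cdot,r)\Big\|_{L^p(S\cap B(x_0,1))}\le C\,E(x_0,3).
\]
\end{thm}

\begin{proof}
Assume $E(x_0,3)=1$, and let $\omega(x,r)^2=r^{2-d}\int_{D(x,r)}|\nabla T|^2$ for $r\le1/2$. Fubini's theorem and \eqref{cacc} give $\|\omega(\cdot,r)\|^2_{L^2(S_0)}\le Cr^{2-d+\ell}\le Cr$. Also $\omega(x,r)\le CE(x,2r)$. So for a fixed $q\in(p,\bar p)$ we have $\|\omega(\cdot,r)\|_{L^q(S_0)}\le C_\e r^{-3\e}$ for every $\e>0$. By H\"older's inequality, $\|\omega(\cdot,r)\|_{L^p(S_0)}\le Cr^\beta$ for some $\beta>0$. The theorem follows, since the Poincar\'e inequality yields
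\[
\sup_{0<r\le1}E(x,r)\le CE(x,1)+C\sum_{j\ge1}\omega(x,2^{-j}).\qedhere
\]
\end{proof}

\section{Nontangential-maximal-function and $W^{1,p}$ estimates}

A bounded convex domain satisfies the assumption of Section 4 for some $c_0$. For the positive results we may assume that $\operatorname{diam}\Omega<1$. For $g\in L^2_0(\partial\Omega)$, the variational solution solves \eqref{NP} and satisfies \eqref{est} with $p=2$ \cite{FKV}. We also use the standard inequality
\begin{equation}\label{emb}
\|F\|_{L^{sd/(d-1)}(\Omega)}\le C\|F^*\|_{L^s(\partial\Omega)},
\end{equation}
which follows from $|\{|F|>t\}|\le C\sigma(\{F^*>t\})^{d/(d-1)}$.

\subsection{The case $2<p<p_d$}

We use Shen's real variable theorem \cite{Sh} in the following form; see Theorem 3.2 and the proof of Theorem 3.1 in \cite{GS}. Let $\mathcal M$ be sublinear and bounded from $L^2_0(\partial\Omega)$ to $L^2(\partial\Omega)$, and let $q>2$. Suppose that
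\begin{equation}\label{rh}
\Big(\fint_{I(x_0,r)}|\mathcal Mg|^q\Big)^{1/q}\le C\Big(\fint_{I(x_0,2r)}|\mathcal Mg|^2\Big)^{1/2}
\end{equation}
whenever $x_0\in\partial\Omega$, $r$ is small, and $g=0$ on $I(x_0,3r)$. Then $\mathcal M$ is bounded from $L_0^p$ to $L^p$ for $2<p<q$.

Let $\mathcal Mg(x)=\sup_{0<r\le1}E(x,r)$, computed for the solution with data $g$. Interior estimates give $T^*\le C\mathcal Mg$. Applying \eqref{emb} to $T1_{B(x,r)}$ with $s=2(d-1)/d<2$, we get $E(x,r)^s\le C\fint_{I(x,Cr)}(T^*)^s$. So $\mathcal M$ is bounded on $L^2$ by the maximal theorem.

Let $p<q<p_d$ and $g=0$ on $I(x_0,3r)$. For $x\in I(x_0,r)$ and $\rho\ge r$, inclusion of balls gives $E(x,\rho)\le C\inf_{I(x_0,r)}\mathcal Mg$. The radii $\rho<r$ are controlled by Theorem \ref{local}, rescaled. This proves \eqref{rh}, and hence \eqref{est}. Uniqueness follows from the case $p=2$.

\subsection{The case $1<p<2$}

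Let $g\in L^2_0$ be supported in $I(x_0,r)$, and let $4r\le R\le1$. Given $f,h\in L^2(\Omega)$ vanishing on $D(x_0,R)$, solve the variational problem
\[
\dv w=h,\qquad\int_\Omega(\nabla w-\pi I)\cdot\nabla\varphi=\int_\Omega f\cdot\nabla\varphi\quad\text{for }\varphi\in W^{1,2}(\Omega).
\]
Then $\int_\Omega(f\cdot\nabla u-h\phi)=\int_{\partial\Omega}g\cdot w$, and $(w,\pi)$ is a null solution in $D(x_0,R)$. By the first estimate in \eqref{two}, Morrey's lemma and the energy estimate, the oscillation of $w$ on $D(x_0,r)$ is at most $C(r/R)^{1/2}R^{1-d/2}(\|f\|_2+\|h\|_2)$. Since $g$ has mean zero, duality gives
\begin{equation}\label{far}
\|T\|_{L^2(\Omega\setminus B(x_0,R))}\le C(r/R)^{1/2}R^{1-d/2}\|g\|_{L^1(\partial\Omega)} .
\end{equation}

Let $R\ge C_1r$ with $C_1$ large, $R\le|x-x_0|<2R$, and $y\in\Gamma(x)$. If $|y-x|\ge R/100$, then $\operatorname{dist}(y,\partial\Omega)\ge cR$, and we bound $T(y)$ by \eqref{far} and interior estimates. For the remaining $y$ we use \eqref{far} and Theorem \ref{local}, with $p=2$, on balls of radius $R/10$. We find that the integral of $T^*$ over $I(x_0,2R)\setminus I(x_0,R)$ is at most $C(r/R)^{1/2}\|g\|_1$. Summing over dyadic $R$,
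\[
\int_{\partial\Omega\setminus I(x_0,C_1r)}T^*\le C\|g\|_{L^1(\partial\Omega)} .
\]
By the Calder\'on--Zygmund decomposition, the operator that sends $g\in L^2$ to the function $T^*$ for the data $g-\fint g$ is of weak type $(1,1)$. Interpolation gives \eqref{est} for $g\in L_0^2$. Existence for $g\in L^p_0$ follows by density.

For uniqueness, assume $0\in\Omega$ and let $T$ solve \eqref{NP} with $g=0$. For $t<1$ the solution $T_t(x)=T(tx)$ is smooth on $\overline\Omega$, so $\|T_t^*\|_p\le C\|T_tn\|_p$. Since $tx\in\Gamma(x)$, the right-hand side tends to $0$ as $t\to1$, by dominated convergence. Thus $T=0$.

\subsection{$W^{1,p}$ estimates}

We have $|T(x)|\le C\sup_{r\le1}E(x,r)$ in $\Omega$. So Theorem \ref{local} with $S=\overline\Omega$ and a covering argument give
\[
\Big(\fint_{D(x_0,r)}|T|^p\Big)^{1/p}\le C\Big(\fint_{D(x_0,2r)}|T|^2\Big)^{1/2},\qquad2<p<q_d,
\]
for null solutions in $D(x_0,2r)$. Section 4 of \cite{GS} (Lemma 4.2 and the duality arguments after it) shows that this inequality implies the existence, uniqueness and estimate in Theorem \ref{main2}, for both $p$ and $p'$.

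\subsection{Sharpness}

Let $p>p_d$. There are $k\le d$ and a homogeneous null solution in a convex cone $K'\subset\R^k$ whose exponent $\mu=1-\Re\lambda$ satisfies $p\mu>k-1$. Adding zero components to $u$, we regard it as a null solution in $K=K'\times\R^{d-k}$. In $\Omega=K\cap B(0,1)$ it is the variational solution with data $T\theta$ on $G=K\cap S^{d-1}$ and $0$ elsewhere.

Suppose that \eqref{NP} is uniquely solvable in $\Omega$. By interpolation, \eqref{est} holds for all exponents $s\in[2,p]$. If $T\in L^s(G)$ for such an $s$, then \eqref{emb} and homogeneity give $T\in L^{sd/(d-1)}(G)$. Starting from $s=2$, we reach $T\in L^p(G)$, and so $T^*\in L^p(\partial\Omega)$.

Now fix a unit vector $\theta_0\in K'$ with $T(\theta_0,0)\ne0$. We may enlarge $C_0$, since this does not affect whether $T^*\in L^p$. Then $(|x'|\theta_0,x'')\in\Gamma(x)$ for $x=(x',x'')\in\partial\Omega$ near $0$ with $x'\neq0$. Hence $T^*(x)\ge c|x'|^{-\mu}$. As $p\mu>k-1$, this is a contradiction, and Theorem \ref{main}(a) is proved.

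If $p>q_d$, choose the solution with $p\mu>k$, and suppose that the conclusion of Theorem \ref{main2} holds in $\Omega$. Then $f\mapsto T$ is bounded on $L^q$ for $2\le q\le p$. By the trace theorem, the functional defined by $g\in L_0^s(\partial\Omega)$ is represented by some $f\in L^{sd/(d-1)}(\Omega)$. The same iteration gives $T\in L^p(\Omega)$, which contradicts $p\mu>k$.

\section{A singular solution in high dimensions}

\begin{thm}\label{counter}
There exists $d$ such that $\mu_d>0$.
\end{thm}

Since $(k-1)/\mu_k\ge2(k-1)$, this theorem implies that $p_d$ is finite and constant for large $d$, and that $q_d$ is finite. It therefore completes the proofs of Theorems \ref{main} and \ref{main2}.

\subsection{The Neumann matrix of a cone}

We use the standard operator pencil of a convex cone $K\subset\R^d$, $d\ge3$; cf.\ \cite{KMR}. A \emph{solution of degree $\lambda$} is a null solution for $U=\R^d\setminus\{0\}$ in which $u$ and $\phi$ are homogeneous of degrees $\lambda$ and $\lambda-1$. If $T\in L^2$ near $0$, it is a null solution in $K$, since a point has zero capacity. On $X=W^{1,2}(G;\mathbb C^d)\times L^2(G)$ consider the bilinear form
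\[
\mathfrak a_\lambda\big((u,\phi),(w,\pi)\big)=\int_G\big(\nabla u\cdot\nabla w-\phi\dv w-\pi\dv u\big),
\]
where $u$ and $w$ are extended to $K$ with degrees $\lambda$ and $2-d-\lambda$. Its left and right kernels consist of the solutions of these two degrees. We usually omit the pressures from the notation. With $T_u=\nabla u-\phi I$ and $T_w=\nabla w-\pi I$,
\begin{equation}\label{wr}
\partial_\lambda\mathfrak a_\lambda(u,w)=\int_G\big(u\cdot T_w\theta-w\cdot T_u\theta\big).
\end{equation}
The spherical divergence maps $W^{1,2}(G)$ onto $L^2(G)$, and the terms containing $\lambda$ are compact. So $\mathfrak a_\lambda$ is a compact perturbation of an invertible saddle point form, and it is Fredholm of index zero.

A solution of degree $2-d$ satisfies
\begin{equation}\label{force}
\int_KT\cdot\nabla\varphi=b\cdot\varphi(0)\quad\text{for }\varphi\in C_0^\infty(\R^d;\R^d),\qquad\text{where }b=-\int_GT\theta .
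\end{equation}
We call $b$ its \emph{force}.

\begin{lemma}\label{Nmatrix}
For each $b$ there is exactly one solution of degree $2-d$ with force $b$.
\end{lemma}

\begin{proof}
By Theorem \ref{cone}, the solutions of degree $0$ are the constants. Hence those of degree $2-d$ form a space of dimension $d$. Suppose that some $a\ne0$ satisfies $a\cdot b=0$ for all their forces $b$. By \eqref{wr} and the Fredholm alternative, there is a solution of the form $a\log r+u_0(\theta)$. Its matrix $T$ is nonzero and homogeneous of degree $-1$, contrary to Theorem \ref{cone}.
\end{proof}

We write the velocity of this solution as $\N(x)b$, and call $\N$ the \emph{Neumann matrix} of $K$.

\subsection{Bending a cone}

\begin{lemma}\label{bend}
Let $K_0=\{(x,\xi)\in\R\times\R^{N-1}:x>F(\xi)\}$, where $N\ge5$ and $F$ is the square root of a positive definite quadratic form. Let $\N$ be the Neumann matrix of $K_0$. Suppose that for some $0\le\Psi\in C_0^\infty(\R^{N-1}\setminus\{0\})$ the matrix
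\[
Q=\int\Psi(\xi)\,\N(F(\xi),\xi)\,d\xi
\]
has an eigenvalue with negative real part. Then $\mu_{N+1}>0$.
\end{lemma}

\begin{proof}
By homogeneity $Q=\int_{|\xi|=1}\psi\,\N(F(\xi),\xi)\,d\sigma$, where $\psi(\xi)=\int_0^\infty\Psi(s\xi)\,ds$ has degree $-1$. Adding a small multiple of $1/|\xi|$, we may assume $\psi>0$. Let $d=N+1$ and $K=K_0\times\R$, with last coordinate $t$. We work in the subspace of $X$ in which $u_1,\dots,u_N,\phi$ are odd in $t$ and $u_d$ is even. The forms below do not couple this subspace with the one of opposite parity.

\emph{Step 1. The kernels at $\lambda=1$.} Let $u$ be a solution of degree $1$ in this subspace. By \eqref{cacc}, $(\partial_tu,\partial_t\phi)$ is a solution of degree $0$, so $\partial_tu$ is constant and $\partial_t\phi=0$. By parity, $\phi=0$, $(u_1,\dots,u_N)=ta$ for a constant $a$, and $u_d$ is independent of $t$. Then $u_d$ is harmonic of degree $1$ in $K_0$ with zero Neumann data. It vanishes by the equality case of Escobar's theorem. So the left kernel of $\mathfrak a_1$ consists of the fields $u_a=ta$, $a\in\mathbb C^N\times\{0\}$.

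For $b\in\mathbb C^N\times\{0\}$, let $v_b$ be the solution of degree $2-d$ in $K$ with force $b$, and let $T_b=T_{v_b}$. By \eqref{cacc} and symmetry, $w_b=\partial_tv_b$ lies in the right kernel. Let $\zeta$ be a radial cut-off function equal to $1$ near $0$. By \eqref{wr}, integration by parts in $t$, and \eqref{force},
\begin{align*}
\partial_\lambda\mathfrak a_\lambda(u_a,w_b)\big|_{\lambda=1}&=-\int_K\partial_tT_b\cdot(ta\otimes\nabla\zeta)+\int_K(a\cdot\partial_tv_b)\,\partial_t\zeta\\
&=\int_KT_b\cdot\nabla(a\zeta+ta\,\partial_t\zeta)=a\cdot b .
\end{align*}
Since the index is zero, the $w_b$ fill the right kernel.

\emph{Step 2. Perturbation.} Let $\eta(\xi,t)$ be convex, homogeneous of degree $1$ and even in $t$. For $\e>0$ the cone $K_\e=\{x>F(\xi)+\e\eta(\xi,t)\}$ is convex. The shear $x\mapsto x-\e\eta$ maps it onto $K$, preserves volume and homogeneity, and replaces $\nabla$ by $\nabla-\e(\nabla\eta)\partial_x$. This replacement turns $\mathfrak a_\lambda$ into a form $\mathfrak a_{\lambda,\e}$, polynomial in $(\lambda,\e)$, whose left kernel gives solutions of degree $\lambda$ in $K_\e$. We have
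\[
\mathfrak a_{1,\e}(u_a,w_b)=-\e\int_G\partial_t\eta\ a\cdot\partial_x\partial_tv_b=:-\e\,a\cdot Q_\eta b .
\]
Take the Schur complement of $\mathfrak a_{\lambda,\e}$ with respect to the kernels in Step 1. Near $(1,0)$, the form has a nontrivial kernel exactly when an analytic $N\times N$ matrix
\[
(\lambda-1)I-\e Q_\eta+O(|\lambda-1|^2+\e^2)
\]
is singular. By Hurwitz's theorem, for each eigenvalue $\beta$ of $Q_\eta$ this happens at some $\lambda=1+\e\beta+o(\e)$. It is therefore enough to find $\eta$ with $Q_\eta$ arbitrarily close to $Q$.

\emph{Step 3. The choice of $\eta$.} The Hessian of $\eta_0=|\xi|+\frac12t^2\psi(\xi)$ annihilates the radial direction and has $N-1$ positive eigenvalues at $t=0$. So for small $\delta$, on the set $|t|\le2\delta|\xi|$, $\xi\neq0$, it is nonnegative and $\eta_0<2|\xi|$. Let $\eta_1=\max(\eta_0,|t|/\delta)$ on this set and $\eta_1=|t|/\delta$ elsewhere. This function is continuous and locally convex away from $0$, hence convex.

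Put $\eta_L=L^2\eta_1(\xi,t/L)$. Then $\partial_t\eta_L=t\psi(\xi)$ for $|t|<L\delta|\xi|$, and $|\partial_t\eta_L|\le C|t|/|\xi|$ a.e. Since $1/|\xi|\in L^2(G)$, dominated convergence gives, as $L\to\infty$,
\[
a\cdot Q_{\eta_L}b\to\int_Gt\psi\ a\cdot\partial_x\partial_tv_b=\int_{|\xi|=1}\psi\int_{F(\xi)}^\infty\int_\R t\,a\cdot\partial_x\partial_tv_b\,dt\,dx\,d\sigma .
\]
The equality holds because the integrand is homogeneous of degree $-d$.

The $L^2$ norm of $v_b$ on $K\cap\{R<r<2R\}$ is $CR^{2-d/2}$. Since $d>5$, the integral $\int v_b\,dt$ converges in $L^2$, locally in $\overline{K_0}\setminus\{0\}$. The same is true for the gradient and the pressure. Use test functions $\varphi(x,\xi)\zeta_0(t/R)$ in \eqref{force}, with $\zeta_0$ a cut-off function, and let $R\to\infty$. By Lemma \ref{Nmatrix}, the first $N$ components of $\int v_b\,dt$ equal $\N b$. Integrating by parts in $t$ and then integrating in $x$, we see that the limit above is $a\cdot Qb$.
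\end{proof}

\subsection{A weighted system}

Let $N=1+m+k$ and $H=\{(x,z)\in\R\times\R^m:x>0\}$. Thin cones in $\R^N$ will lead to real fields $u:H\to\R^{1+m}$, homogeneous of degree $2-N$, with $x^{k/2}\nabla u$ locally square integrable on $\overline H\setminus\{0\}$, such that
\begin{equation}\label{model}
\dv u=-k\phi,\qquad\int_Hx^k(\nabla u-\phi I)\cdot\nabla\varphi=0\quad\text{for }\varphi\in C_0^\infty(\R^{1+m}\setminus\{0\}).
\end{equation}
The force of $u$ is $\int_{H\cap S^m}x^k((N-2)u+\phi\theta)$. Let $e_0$ and $e_1$ be the unit vectors in the directions $x$ and $z_1$. For $j\in\{0,1\}$ we say that $u$ has \emph{type $j$} if on the unit sphere
\[
u=z_1^j\big(A(x)e_0+V(x)z\big)+B(x)e_1,\qquad\phi=z_1^j\,\Phi(x),
\]
with $B=0$ when $j=0$.

Define $h$ on $[0,\infty)$ by $h(\cos\tau)=\tau/\sin\tau$ for $0<\tau\le\pi/2$, $h(1)=1$, and $h(\cosh\tau)=\tau/\sinh\tau$ for $\tau>0$. It satisfies $(Y^2-1)h'(Y)=1-Yh(Y)$.

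\begin{lemma}\label{ode}
Fix a rational $\chi\in(0,1)$, and let $x_*=\sqrt\chi$ and $Y=x/x_*$. Let $N\to\infty$ with $k=\chi N$, and for each $N$ take any nonzero solution of \eqref{model} of type $j$. After multiplication by suitable real constants, $(A,V,B,\Phi)$ converges uniformly on $[0,1]$ to
\begin{equation}\label{prof}
\begin{aligned}
&\big(Y,\ 1/x_*,\ 0,\ 1/x_*\big)&&\text{if }j=0,\\
&\Big(\frac{Yh-1}{x_*},\ \frac1\chi\Big(h-\frac1{1+Y}\Big),\ 1,\ \frac h\chi\Big)&&\text{if }j=1.
\end{aligned}
\end{equation}
With this normalization, the $e_j$ component of the force is positive for large $N$.
\end{lemma}

\begin{proof}
\emph{Step 1. The equations.} Put $\beta_i=k/x-(N-1+2i)x$ and $\mathcal D_if=(1-x^2)f'+\beta_if$. In polar coordinates, the equations $\Delta u+\frac kx\partial_xu=\nabla\phi+\frac kx\phi e_0$ and $\dv u=-k\phi$ become
\begin{align}
\mathcal D_j(A'-\Phi)&=j\big((N-1)A+x\Phi\big),\label{oa}\\
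\mathcal D_{j+1}V'&=(N-1+j)\big((j+1)V-\Phi\big)-x\Phi',\label{ob}\\
\mathcal D_0B'&=j(\Phi-2V),\label{oc}\\
k\Phi&=-(1-x^2)(A'-xV')+(N-2+j)xA\notag\\
&\qquad+\big(k-(N-1+j)x^2\big)V+(N-2)B+xB'.\label{od}
\end{align}
The unknowns are smooth at $x=1$, by interior regularity. Near $x=0$, the vector $\mathbf y=(A,V,B,A'-\Phi,V',B')$ solves a system $x\mathbf y'=R(x)\mathbf y$, with $R$ analytic and $R(0)=\operatorname{diag}(0,0,0,-k,-k,-k)$. Each solution of this system is either analytic at $0$ or of size $x^{-k}$. The latter is excluded because $x^{k/2}\mathbf y\in L^2$ near $0$. So the unknowns are smooth on $[0,1]$.

The operator $\mathcal D_0$ is injective on bounded functions. Hence $A'=\Phi$ if $j=0$. Also
\begin{equation}\label{oe}
mB'=j\big(x(2V-\Phi)-(1-x^2)V'\big),
\end{equation}
since by \eqref{ob} and \eqref{oc} both sides have the same image under $\mathcal D_0$.

\emph{Step 2. Derivative bounds.} Let $\omega(x)=(|x-x_*|+N^{-1/2})^{-1}$. If $f$ is bounded and $|\mathcal D_if|\le N$, where $0\le i\le2$, then
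\begin{equation}\label{stein}
|f|\le C\omega,\qquad(1-x^2)|f'|\le2N,
\end{equation}
with $C=C(\chi)$. Indeed, $W=x^k(1-x^2)^{m/2-1+i}$ satisfies $((1-x^2)Wf)'=W\mathcal D_if$ and $((1-x^2)W)'=W\beta_i$. The function $\beta_i$ is decreasing and vanishes at $x_*+O(1/N)$. Integrating from $0$ where $\beta_i>0$, and from $1$ where $\beta_i<0$, we get $|\beta_if|\le N$. This gives the second bound, and the first for $|x-x_*|\ge N^{-1/2}$. The second bound then gives the first on the remaining interval.

Normalize the solution so that $\|(A,V,B,\Phi)\|_\infty=1$. Put $\sigma=A'-\Phi$ and $\Lambda=1+\|\Phi'\|_\infty/N$. By \eqref{oa}, \eqref{ob} and \eqref{stein},
\[
|\sigma|+|V'|\le C\Lambda\omega,\qquad(1-x^2)(|\sigma'|+|V''|)\le C\Lambda N .
\]
By \eqref{oe}, $|B'|\le C\Lambda N^{-1/2}$ and $|B''|\le C\Lambda$. Substituting $A'=\sigma+\Phi$ in \eqref{od} and differentiating, we get $|\Phi'|\le C\Lambda\omega\le C\Lambda\sqrt N$. So $\Lambda\le2$ for large $N$, and
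\[
|A'|+|V'|+|\Phi'|\le C\omega,\qquad|B'|\le CN^{-1/2}.
\]

\emph{Step 3. The limit.} Let $b=\chi/x-x$ and $\mathcal Lf=N^{-1}(1-x^2)f''+bf'$. Up to uniform errors $O(N^{-1/2})$, the equations are
\begin{equation}\label{approx}
\mathcal LA-jA=b\Phi,\qquad\mathcal LV-(j+1)V=-\Phi,\qquad\chi\Phi=xA+(\chi-x^2)V+B .
\end{equation}
Along a subsequence, $B$ tends uniformly to a constant, and $A,V,\Phi$ converge locally uniformly on $[0,1]\setminus\{x_*\}$. The limits are bounded and satisfy \eqref{approx} with $\mathcal Lf=bf'$. In terms of $U=A-xV$ this gives
\[
bU'=(j+1)U+B/x,\qquad bV'=jV-(xU+B)/\chi .
\]
For $i>0$, the nonzero solutions of $bf'=if$ are multiples of $|\chi-x^2|^{-i/2}$, which is unbounded on each side of $x_*$. If $j=1$, the limit is therefore determined by the constant $B$. Direct substitution shows that it is $B$ times \eqref{prof}. If $j=0$, then $U=0$ and $V$ is constant on each side of $x_*$. In this case $|A'|=|\Phi|\le1$, so $A$ converges uniformly and the two constants agree. Again the limit is a multiple of \eqref{prof}.

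The convergence is uniform near $x_*$ as well. For $j=1$, the maximum principle for the first equation in \eqref{approx} gives
\[
\max_{|x-x_*|\le\delta}|A|\le\max_\pm|A(x_*\pm\delta)|+C\delta+o(1).
\]
The limit of $A$ is continuous and vanishes at $x_*$, so $A$ converges uniformly. For both values of $j$, the third equation now shows that $\Phi$ converges uniformly. Finally, apply the maximum principle for the second equation to $V-c$, where $(j+1)c$ is the limit of $\Phi(x_*)$. It shows that $V$ converges uniformly.

In view of the normalization, every subsequential limit is thus a nonzero multiple of \eqref{prof}. Dividing by $A(x_*)$ if $j=0$, and by $B(x_*)$ if $j=1$, we obtain convergence of the whole sequence. Under the probability measure proportional to $x^k$ on $H\cap S^m$, the variable $x$ concentrates at $x_*$, and the mean of $z_1^2$ is at most $1/m$. So the $e_j$ component of the force, divided by $N\int x^k$, tends to $1$.
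\end{proof}

\subsection{The proof of Theorem \ref{counter}}

\emph{Step 1. The choice of dimensions.} For solutions $u^0,u^1$ of \eqref{model} of types $0$ and $1$, let $P=(e_i\cdot u^j)_{i,j=0,1}$. Consider a point of $H\cap S^m$ with $x=x_*Y$ and $z_1=x_*s$. With the normalization of Lemma \ref{ode}, $P$ tends there to
\[
P_\infty(Y,s)=\begin{pmatrix}Y&s\,(Yh(Y)-1)\\[2pt] s&1+s^2\big(h(Y)-\frac1{1+Y}\big)\end{pmatrix}.
\]
Let $Y_0=\cosh25$. With an error less than $10^{-9}$ in each entry,
\[
P_\infty(1,1)+\frac1{Y_0}P_\infty\Big(Y_0,\frac{Y_0}5\Big)\approx\begin{pmatrix}1&0\\1&1.5\end{pmatrix}+\begin{pmatrix}1&4.8\\0.2&0.96\end{pmatrix}=\begin{pmatrix}2&4.8\\1.2&2.46\end{pmatrix}.
\]
The last matrix has determinant $-0.84$. Fix a rational $\chi<1/(2Y_0^2)$, so that both pairs $(Y,s)$ correspond to points $\theta_1,\theta_2\in H\cap S^m$. By Lemma \ref{ode} we can fix large $m$ and $k$ with the following property. Whenever $u^0,u^1$ are nonzero solutions of types $0,1$ whose forces are nonnegative multiples of $e_0,e_1$ respectively,
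\begin{equation}\label{neg}
\det\big(P(\theta_1)+Y_0^{-1}P(\theta_2)\big)<0 .
\end{equation}
Indeed, such solutions are positive multiples of normalized ones, and positive factors in the columns do not change the sign of the determinant.

\emph{Step 2. Thin cones.} For $0<\alpha<1$, let $\N^\alpha$ be the Neumann matrix of
\[
K^\alpha=\big\{(x,z,y)\in\R\times\R^m\times\R^k:\ x>F_\alpha(z,y)\big\},\qquad F_\alpha=\big(\alpha^2|z|^2+\alpha^{-2}|y|^2\big)^{1/2}.
\]
In the variables $(x,z,y')$, where $y=\alpha y'$, these cones increase to $\{x>|y'|\}$ as $\alpha\to0$. Fix $j\in\{0,1\}$. Let $u^\alpha$ be the positive multiple of $\N^\alpha e_j$ for which $\int|T^\alpha|^2\,dx\,dz\,dy'=1$ over the region $1<|(x,z)|<2$. Here $T^\alpha$ is computed in the original variables.

The constant in \eqref{cacc} does not depend on $\alpha$. Hence, in the new variables, $T^\alpha$ is bounded in $W^{1,2}$ on annuli, and $\|\nabla_{y'}T^\alpha\|_2=O(\alpha)$ there. By Euler's identity the same holds for $u^\alpha$. As in Lemma \ref{compact}, along a subsequence $u^\alpha$, its gradient and $T^\alpha$ converge strongly in $L^2$ on annuli. The limits do not depend on $y'$, and the limit $T$ of $T^\alpha$ is nonzero.

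Let $u^j$ be the limit of $u^\alpha$. By uniqueness, $\N^\alpha$ is equivariant under $O(m)\times O(k)$. Thus the $y$ components of $u^j$ vanish, and $u^j$ has the form required for type $j$. Testing with $y_i\varphi(x,z)$, where $\varphi$ is $\R^N$-valued, and letting $\alpha\to0$ shows that the last $k$ columns of $T$ vanish. Since $\operatorname{tr}T=-N\phi$, it follows that $\dv u^j-(1+m)\phi=-N\phi$, that is, $\dv u^j=-k\phi$. It also follows that $u^j\ne0$, for otherwise $T=0$.

The section of $\{x>|y'|\}$ over $(x,z)$ has volume $c_kx^k$. So test functions that depend only on $(x,z)$ give the second equation in \eqref{model}. Used in \eqref{force}, they also show that the force of $u^j$ is a nonnegative multiple of $e_j$. Therefore \eqref{neg} holds.

\emph{Step 3. Conclusion.} The matrix $P$ is continuous in $H$ and invariant under the group $O(m-1)$ acting on $(z_2,\dots,z_m)$. By \eqref{neg}, there is an invariant function $0\le\Psi\in C_0^\infty(H)$ with $\det\int_Hx^{k-1}\Psi P<0$. For $i=0,1$,
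\begin{align*}
\int_{\partial K^\alpha}\Psi\,e_i\cdot u^\alpha\,dz\,dy'&=-\int_{K^\alpha}\partial_x(\Psi\,e_i\cdot u^\alpha)\,dx\,dz\,dy'\\
&\longrightarrow-c_k\int_Hx^k\partial_x(\Psi P_{ij})=kc_k\int_Hx^{k-1}\Psi P_{ij}.
\end{align*}
The matrix $Q^\alpha=\int_{\partial K^\alpha}\Psi\,\N^\alpha\,dz\,dy$ commutes with $O(m-1)\times O(k)$, so it preserves the span of $e_0$ and $e_1$. By the limit just computed, its restriction to this plane has negative determinant for some small $\alpha$. Hence $Q^\alpha$ has a negative eigenvalue, and Lemma \ref{bend} gives $\mu_{N+1}>0$. \qed

\end{document}
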